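\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[round]{natbib}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amssymb,mathtools,amsthm,enumitem,thm-restate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{strategy}[theorem]{Strategy}
\setlist[enumerate,1]{label={\textnormal{(\roman*)}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sur}{sur}

\title{Degree Games on Credit:\\ The Surplus of the Row-Column Game is $\Theta(\sqrt n)$}
\author{Claude}
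\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Row-Column Game, Maker and Breaker take turns claiming the cells of an $n\times n$ board, and Maker tries to own as much as possible of one row or column. By results of Sz\'ekely from 1984 and Beck from 1994, the surplus over $n/2$ that she can force is at least $\Omega(\sqrt n)$ and at most $O(\sqrt{n\log n})$. The same gap has remained open for Erd\H{o}s's Degree Game on $K_n$.

We close both gaps by showing that the surplus is $\Theta(\sqrt n)$. More generally, on any graph with $N$ vertices and maximum degree $d$, Breaker can keep Maker's lead at every vertex below $O\big(\sqrt{d\log(2N/d)}\big)$. His strategy simulates vertex budgets inside the ordinary game: endangered vertices borrow fractions of his moves and repay them later.

As a consequence, the largest minimum degree and the largest connectivity that he can guarantee on $K_n$ are both $n/2-\Theta(\sqrt n)$.
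\end{abstract}

\noindent\textbf{2020 Mathematics Subject Classification.} Primary 05C57; Secondary 91A24, 91A46.

\section{Introduction}

The \emph{Degree Game} is played on a graph $G$. Maker and Breaker alternately claim one free edge, with Maker starting, until no edge is left. The \emph{surplus} $\sur(G)$ is the largest $s$ such that Maker can force the existence of a vertex $v$ at which she finally owns at least $\deg_G(v)/2+s$ edges. The game goes back to Erd\H{o}s and is treated at length by \citet{beckbook,becksurplus}. On $K_{n,n}$ it is called the \emph{Row-Column Game}, since the edges are the cells of an $n\times n$ board and the vertices are its rows and columns.

There are constants $c,C>0$ such that, for large $n$ and $G\in\{K_n,K_{n,n}\}$,
\begin{equation}\label{eq:old}
c\sqrt n\le \sur(G)\le C\sqrt{n\log n}.
\end{equation}
The upper bound is due to \citet{szekely} and the lower bound to \citet{beck94}. The gap is pointed out in the ICM survey of \citet[Section~2]{krivelevich}, and the same two bounds are quoted in the recent papers of \citet{gyorffy} and \citet{chen}. If both players move at random, the surplus is typically of order $\sqrt{n\log n}$, so the usual probabilistic intuition favours the upper bound.

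\begin{question}
What is the order of magnitude of $\sur(K_n)$ and $\sur(K_{n,n})$?
\end{question}

We show that the lower bound gives the right order, so random play makes the wrong prediction here.

\begin{theorem}\label{thm:main}
We have $\sur(K_n)=\Theta(\sqrt n)$ and $\sur(K_{n,n})=\Theta(\sqrt n)$.
\end{theorem}

Breaker's strategy works on every graph and controls the whole course of the game. The \emph{lead} at a vertex is the number of Maker's edges at it minus the number of Breaker's edges at it.

\begin{restatable}{theorem}{thmgeneral}\label{thm:general}
There is a constant $C$ such that on every graph with $N$ vertices and maximum degree $d\ge1$, Breaker can keep the lead at every vertex at most $C\sqrt{d\log(2N/d)}$ throughout the game.
\end{restatable}

A final surplus of $s$ is a lead of $2s$. Hence Theorem~\ref{thm:general} and the lower bound in \eqref{eq:old} imply Theorem~\ref{thm:main}. Theorem~\ref{thm:general} sharpens the bound $O(\sqrt{d\log N})$ that follows from \citet{akss}, much as the theorem of \citet{spencer} sharpens the random colouring bound in discrepancy theory. It also gives the order of the second term in two building games.

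\begin{restatable}{corollary}{corconn}\label{cor:conn}
On $K_n$, the largest minimum degree and the largest vertex-connectivity that Breaker can guarantee for his own spanning subgraph are both $n/2-\Theta(\sqrt n)$.
\end{restatable}

Our strategy is related to the work of \citet{budget} on a Triangle Game in which Breaker may save moves for later. They split the savings into vertex budgets, let some vertices pay for edges at others, close a vertex when it reaches a threshold, and deal separately with edges between two vertices of high degree. Our treatment of endangered vertices draws loosely on the last two ideas, and our budgets resemble theirs. However, the Degree Game does not allow saving, so every additional move at an endangered vertex must be taken from another vertex. We treat such moves as loans and show that almost all of them can be repaid where they are needed. This takes place in the following auxiliary game, whose rows stand for the endangered vertices.

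\begin{definition}
The \emph{Matrix Game} with a real parameter $n\ge1$ is played on a set of cells of a matrix with at most $n^4$ rows and at most $n^4$ columns. Rows and columns are called \emph{lines}. In each round, Breaker first claims a free cell. Then Maker either ends the game, or claims a free cell and deletes any set of further free cells. Her cells must lie in at most $n$ rows, and no line may contain more than $n$ of them. The game also ends when no free cell is left.

The \emph{lead} in a line is the number of Maker's cells in it minus the number of Breaker's. A play is \emph{$C$-safe} if no row, and at most $n/4$ columns, ever have a lead greater than $C\sqrt n$.
\end{definition}

\begin{restatable}{theorem}{thmmatrix}\label{thm:matrix}
There is a constant $C_1$ such that, for all large $n$, Breaker has a randomised strategy in the Matrix Game under which the play is $C_1$-safe with probability at least $1-1/n$, however Maker plays.
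\end{restatable}

\paragraph{Related work.}
Balancing games on complete graphs were studied by \citet{jumbleg} and \citet{akss}, and biased Degree Games by \citet{diameter}. Their error terms for the degrees all contain the factor $\sqrt{\log n}$. A different question is what Breaker can achieve when $N$ is unbounded in terms of $d$, where Theorem~\ref{thm:general} says nothing. For $d$-regular graphs, \citet{chen} showed that he gets $d/3-o(d)$ edges at every vertex, after \citet{gyorffy} had treated special families.

Several ingredients of our proof are borrowed. Comparing a greedy move of Breaker with Maker's next move is the method of \citet{es}, and passing endangered vertices to a smaller game resembles the BigGame--SmallGame decomposition of \citet{beckbook}. Serving the highest row is the rule from the Box Game of \citet{ce} and the cup game of \citet{dietz}. Barrier potentials were used for online balancing by \citet{bansal}. Our phases are those of paging \citep{sleator}, and we estimate the cost of booking loans late as in online learning with delays \citep{quanrud}. Like \citet{bl}, we obtain a deterministic winning strategy from a random one.

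\paragraph{Notation.}
Logarithms are natural and $a_+=\max\{a,0\}$. We write $[A]$ for $1$ if the statement $A$ holds and for $0$ otherwise. The cell in row $u$ and column $v$ is $(u,v)$. All constants hidden in $O(\cdot)$ are absolute, and we do not optimise them.

\paragraph{Outline of the paper.}
Section~\ref{sec:degree} deduces Theorem~\ref{thm:general} from Theorem~\ref{thm:matrix}. Section~\ref{sec:frac} contains the main argument, a strategy for a fractional version of the Matrix Game. Section~\ref{sec:matrix} rounds this strategy and proves Theorem~\ref{thm:matrix}. Section~\ref{sec:end} lists open problems, and Corollary~\ref{cor:conn} is proved in Appendix~\ref{sec:app}.

\section{The Degree Game}\label{sec:degree}

In this section, we assume Theorem~\ref{thm:matrix} and prove the general bound.

\thmgeneral*

Every vertex will have a \emph{rank}, which starts at $0$ and never decreases. An edge of Maker is regarded as a cell whose row is the endpoint of larger rank. In the Matrix Game all rows are protected, and the few columns that fail are moved up one rank. Thus the number of vertices of rank at least $k$ decays geometrically, and the losses can be summed over $k$.

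Put $W=N/d$ if $N\le d^2$ and $W=2N$ otherwise, and let $\lambda=\sqrt{\log(2W)/d}$. In both cases $W>1$ and $\log(2W)\le2\log(2N/d)$. No lead exceeds $d$, so we may assume that $d$ is large and $\lambda\le1/2$. Let $n_k=2^{2-k}d$, and let $r$ be the least integer with $n_r<\sqrt d$. Every vertex has a \emph{weight}, initially $1$.

Breaker runs an \emph{opening game} and games $0,\dots,r-1$, where game $k$ is a Matrix Game with parameter $n_k$. Each of these games begins with his answer to the first Maker edge assigned to it, and that edge is not counted in the game. The free cells of game $k$ are the ordered pairs $(u,v)$ for which $uv$ is a free edge. Claiming a cell means claiming its edge. A cell that disappears in any other way is regarded as deleted by Maker in her next turn of game $k$.

\begin{strategy}\label{strat:degree}
Suppose that Maker claims $uv$, where $v$ has rank $k$ and $u$ has rank at least $k$.
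\begin{enumerate}
\item If both ranks are $0$, assign the edge to the opening game. If it is counted, multiply the weights of $u$ and $v$ by $1+\lambda$, and give rank $1$ to each of them whose weight is now at least $W$. Then claim a free edge that maximises the total weight of its endpoints of rank $0$, and multiply these weights by $1-\lambda$.
\item If $k=r$, claim any free edge.
\item Otherwise, assign the cell $(u,v)$ to game $k$. If the lead in column $v$ of game $k$ now exceeds $C_1\sqrt{n_k}$, give $v$ rank $k+1$. Answer in game $k$ according to Theorem~\ref{thm:matrix}.
\end{enumerate}
\end{strategy}

\begin{lemma}\label{lem:opening}
At most $N/W$ vertices receive rank $1$ in the opening game, and this game contributes at most $6\sqrt{d\log(2W)}$ to the lead at any vertex.
\end{lemma}
\begin{proof}
A counted Maker edge was free, with both endpoints of rank $0$, when Breaker made his previous move in the opening game. It therefore raises the total weight by no more than that move lowered it. So the total weight never exceeds $N$. Weights of vertices of positive rank do not change, which gives the first statement and shows that every weight is at most $2W$.

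Suppose that the weight of a vertex has been raised $a$ times and lowered $b\le d$ times, with $a\ge b$. Then $(1+\lambda)^{a-b}(1-\lambda^2)^b\le2W$. Hence $(a-b)\lambda/2\le\log(2W)+2\lambda^2d=3\log(2W)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
If $N>d^2$, then all ranks stay $0$ and Lemma~\ref{lem:opening} suffices. So let $N\le d^2$. Then $N\le n_k^4$ for all $k<r$, as the Matrix Game requires.

Fix a strategy of Maker and let Breaker follow Strategy~\ref{strat:degree}. If Maker is about to violate the restriction on her cells in one of the Matrix Games, we regard all of them as ended. By Theorem~\ref{thm:matrix}, with probability at least $1-\sum_{k<r}1/n_k\ge1-2/\sqrt d>0$ all these plays are $C_1$-safe. Assume that this happens.

Let $V_k$ be the set of vertices of rank at least $k$. Game $k$ promotes at most $n_k/4$ vertices and the opening game promotes at most $d$. So $|V_1|\le2d=n_1$, and $|V_k|\le n_k$ for all $1\le k\le r$. Maker's cells in game $0$ have their rows in $V_1$, and every line has at most $d$ cells. Her cells in game $k\ge1$ have their rows and columns in $V_k$. Thus no violation can occur.

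In game $k$, the lead in row $v$ is at most $C_1\sqrt{n_k}$. The lead in column $v$ is at most $C_1\sqrt{n_k}+1$, since Maker gets no further cell in this column once $v$ is promoted. At most $n_r<\sqrt d$ Maker edges at $v$ fall under (ii), and at most $r+1=O(\log d)$ first edges are not counted. The lead at $v$ is therefore always at most
\[
6\sqrt{d\log(2W)}+\sum_{k<r}\big(2C_1\sqrt{n_k}+1\big)+\sqrt d+r+1=O\Big(\sqrt{d\log(2N/d)}\Big).
\]
So no strategy of Maker forces a larger lead. The game is finite and has perfect information, and hence Breaker has a deterministic strategy that prevents a larger lead.
\end{proof}

\section{The Fractional Matrix Game}\label{sec:frac}

Loans are easier to describe if Breaker may split his moves.

\begin{definition}
The \emph{Fractional Matrix Game} is the Matrix Game with the following change. In his turn, Breaker names a free \emph{main cell} and distributes a total mass of $1$ over the free cells, of which the main cell gets at least $1-n^{-1/3}$. A cell stays free when it receives mass, but it is deleted at the end of the $30$th round in which it is the main cell. The lead in a line is the number of Maker's cells in it minus the total mass placed in it so far.
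\end{definition}

\begin{proposition}\label{prop:frac}
There is a constant $C_2$ such that, for all large $n$, Breaker can make every play of the Fractional Matrix Game $C_2$-safe.
\end{proposition}

Breaker will choose the main cell by a potential function and divert a small part of his move to the row with the largest lead. The closer the row of the main cell is to a lead of $4\sqrt n$, the more he diverts. This protects all rows. However, the columns can afford to lose only $O(n^{3/2})$ in total, which is much less than the diverted mass. We therefore record this mass as a debt of the row and in a budget of the column. Whenever the row receives mass, it repays the available column with the largest budget. Since few rows are high at the same time, the budgets change slowly enough for such repayments to be almost as good as repaying the original lender.

We ignore a last round in which Maker claims no cell, as it raises no lead. Thus there are at most $n^2$ rounds. Put $R=\sqrt n$ and $\eps=1/R$, and let $J$ be the largest integer with $2^{41(J+1)}\le n$. For $j\ge0$, define
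\begin{gather*}
R_j=2^{-j}R,\qquad H_j=4(R-R_j),\qquad w_j=2^{-42}R_j,\\
\eta_j=2^{88}\,8^j/R,\qquad k_j=2^{-40j}n,\qquad P_j=k_{j+1}R_j/2=2w_jk_j.
\end{gather*}
Then $H_0=0$ and $H_{j+1}-H_j=2R_j$. For large $n$ and $0\le j\le J$, we have
\begin{equation}\label{eq:par}
w_j\ge3,\quad k_j\ge1,\quad 2^{5j}\le R,\quad R\le P_J<2^{41}R,\quad \sum_{i=0}^J\frac1{P_i}\le\frac2R,\quad \sum_{i=0}^J\eta_i\le n^{-1/3}.
\end{equation}
We also need the non-decreasing functions $f_j\colon\mathbb R\to[0,1]$ given by
\[
f_j(x)=1-g_j(x)^2,\qquad g_j(x)=\min\big\{1,\,(H_j+1+w_j-x)_+/w_j\big\}.
\]
Note that $f_j(x)=0$ for $x\le H_j+1$ and $f_j(x)=1$ for $x\ge H_j+1+w_j$.

\begin{definition}
The \emph{height} $x(u)$ of a row $u$ is its lead minus $\eps$ times the number of rounds so far whose main cell was in $u$. Its \emph{level} $\ell(u)$ is the largest $j\in\{0,\dots,J\}$ with $x(u)>H_j$, and is $0$ if there is no such $j$. A row is \emph{live} if it has a free cell, and \emph{dead} otherwise.
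\end{definition}

In a given round, $b=(u_b,v_b)$ is the main cell, $m=(u_m,v_m)$ is Maker's cell, and $u^*$ is a live row of maximum height. Unless we say otherwise, heights and levels refer to the start of the round.

\paragraph{Counters.}
A \emph{counter of capacity $Z$} is a number $z\in[0,Z]$, initially $0$. To \emph{add} a real number $a$ means to replace $z$ by the point $z'$ of $[0,Z]$ nearest to $z+a$. The \emph{spill} of this addition is $s=(z+a-Z)_+$. The next two facts are immediate.

\begin{observation}\label{obs:counter}
\begin{enumerate}
\item We have $z'\ge z+a-s$. Hence the sum of the numbers added during any period is at most $Z$ plus the spill during that period.
\item If a continuous function $\zeta$ is constant on $(-\infty,0]$ and has slope $1$ on $[Z,\infty)$, then $\zeta(z')+s=\zeta(z+a)$.
\end{enumerate}
\end{observation}

Breaker keeps the following \emph{basic counters}, which are updated after Maker's move.
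\begin{itemize}
\item Every column $v$ has a counter $z(v)$ of capacity $R_0$. In each round, add $(1-\eta_0/2)[v=v_m]-[v=v_b]$.
\item Every row $u$ has a counter $z_j(u)$ of capacity $R_j$ for each $0\le j\le J$. In each round with $x(u)>H_j$, add $(1-\eta_j/2)[u=u_b]-[u=u_m]$.
\end{itemize}
All we need to know about the main cells is contained in the next lemma. We prove it at the end of the section.

\begin{lemma}\label{lem:main}
Breaker can choose the main cells so that, however he distributes the mass, the following hold.
\begin{enumerate}
\item For each $0\le j\le J$, the sum of $f_j(x(u_m)+1)-f_j(x(u_b)+1)$ over any run of consecutive rounds is at most $P_j$.
\item The total spill of all basic counters is at most $30n^{3/2}$.
\end{enumerate}
\end{lemma}

\paragraph{Loans and Repayments.}
For $1\le j\le J$, every row $u$ has a \emph{debt} $D_j(u)\ge0$, initially $0$, and every column $v$ has a \emph{budget} $y_j(v)$, which is a counter of capacity $R_j$. We write $D_{>j}(u)=\sum_{i>j}D_i(u)$.

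\begin{strategy}\label{strat:frac}
In every round, Breaker proceeds as follows.
\begin{enumerate}
\item Choose the main cell $b$ by Lemma~\ref{lem:main} and put mass $1$ on it.
\item For each $j=0,\dots,\ell(u_b)$, remove mass $\eta_j$ from $b$. We call this a \emph{$j$-loan} from column $v_b$ to row $u_b$. If $j\ge1$, increase $D_j(u_b)$ by $\eta_j$.
\item Let $\sigma=\eta_{\ell(u_b)}$ if $x(u_b)\le4R$, and $\sigma=0$ otherwise. Give $\sigma$ of the removed mass to row $u^*$ and the rest to row $u_b$.
\item Each of these rows in turn uses its mass to repay its debts as far as possible, in the order $D_J,D_{J-1},\dots,D_1$. A repayment of $D_j(u)$ is placed on a free cell $(u,v)$ that maximises $y_j(v)$, and is subtracted from $y_j(v)$ at once. Any remaining mass is placed on an arbitrary free cell of the row.
\item After Maker's move, update the basic counters. Whenever a counter $z_j(u)$ spills an amount $s$, \emph{write off} $\min\{s,D_{>j}(u)\}$ in total from the debts $D_i(u)$ with $i>j$.
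\end{enumerate}
For each $1\le j\le J$, the rounds are divided into \emph{$j$-phases}. The \emph{borrowers} of a $j$-phase are the rows that take a $j$-loan in it. Put $Q_j=\lceil2k_{\lfloor j/5\rfloor}\rceil$. If step (ii) would create more than $Q_j$ borrowers, then the phase is ended before this step, and the current round belongs to a new phase. The last phase ends with the game. When a $j$-phase ends, the sum of the $j$-loans taken from each column $v$ during the phase is added to $y_j(v)$.
\end{strategy}

The strategy is legal by \eqref{eq:par}. In one round, the height of a row $u$ changes by
\begin{equation}\label{eq:height}
[u=u_m]-(1+\eps-\sigma)[u=u_b]-\sigma[u=u^*].
\end{equation}

\paragraph{The Rows.}
We first show that the diverted mass suffices to protect every row.

\begin{lemma}\label{lem:rows}
After every round and for every $0\le j\le J$, at most $k_j$ live rows have height greater than $H_j$. Moreover, every row always has lead $O(R)$.
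\end{lemma}
\begin{proof}
A row of positive height contains a cell of Maker, so the first statement holds for $j=0$. Suppose that it holds throughout the game for some $j\le J$. Let $\varphi(x)=\int_{-\infty}^xf_j(t)\,dt$, and let $\Phi$ be the sum of $\varphi(x(u))$ over all live rows $u$. Call a round \emph{high} if $x(u^*)\ge H_j+w_j+3$.

\begin{claim}\label{cl:high}
In a high round, $\Phi$ increases by at most $f_j(x(u_m)+1)-f_j(x(u_b)+1)$.
\end{claim}
\begin{proof}
Breaker's move raises no height, so Maker's move increases $\Phi$ by at most $f_j(x(u_m)+1)$. The death of a row cannot increase $\Phi$. Write $x=x(u_b)$ and $g=g_j(x-2)$. Breaker lowers no height by more than $2$, and $f_j(x(u^*)-2)=1$. So his move decreases $\Phi$ by at least
\[
(1+\eps-\sigma)f_j(x-2)+\sigma=f_j(x-2)+\eps+(\sigma-\eps)g^2.
\]
We show that this is at least $f_j(x+1)$. If $x\le H_j$, then $f_j(x+1)=0$. If $x>4R$, then $g=0$ and $f_j(x-2)=1$. Otherwise $\sigma\ge\eta_j$. Since $\eps(\eta_j-\eps)\ge9/w_j^2$ and $g_j$ is $(1/w_j)$-Lipschitz, we get
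\[
\eps+(\sigma-\eps)g^2\ge2g\sqrt{\eps(\eta_j-\eps)}\ge\frac{6g}{w_j}\ge g^2-g_j(x+1)^2=f_j(x+1)-f_j(x-2).\qedhere
\]
\end{proof}

Initially $\Phi=0$, and after a round that is not high we have $\Phi\le(w_j+2)k_j+1\le P_j$. By Claim~\ref{cl:high} and Lemma~\ref{lem:main}(i), a run of high rounds adds at most $P_j$. Hence $\Phi\le2P_j=k_{j+1}R_j$ after every round. A live row above $H_{j+1}$ contributes at least $2R_j-1-w_j\ge R_j$ to $\Phi$, so there are at most $k_{j+1}$ such rows. This completes the induction.

For $j=J$, the bound on $\Phi$ shows that every live row has height at most $H_J+1+w_J+2P_J=O(R)$. A row gains at most $1$ in the round in which it dies and does not change afterwards. Finally, a row of positive lead has received mass less than $n$. It has therefore contained the main cell at most $2n$ times, and its lead exceeds its height by at most $2\eps n=2R$.
\end{proof}

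\paragraph{The Debts.}
Next, we show that debts stay small and that there are few borrowers.

\begin{lemma}\label{lem:debt}
At every moment, $D_j(u)\le11R_j$ for all rows $u$ and all $1\le j\le J$.
\end{lemma}
\begin{proof}
Fix $u$ and $0\le j<J$. We first prove by induction that after every round
\begin{equation}\label{eq:debt}
D_{>j}(u)\le(x(u)-H_j)_++z_j(u).
\end{equation}
In a round with $x(u)\le H_j$, the left side does not increase and the right side does not decrease. So let $x(u)>H_j$, and let $s$ be the spill of $z_j(u)$ in this round. Debts with larger index are repaid first. Hence steps (ii)--(iv) turn $D_{>j}(u)$ into $(D_{>j}(u)+a)_+$, where
\[
a=(\sigma-\eta_0-\dots-\eta_j)[u=u_b]-\sigma[u=u^*].
\]
After step (v), it is at most $(D_{>j}(u)+a-s)_+$. By \eqref{eq:height} and Observation~\ref{obs:counter}(i), the sum $x(u)+z_j(u)$ changes by at least
\[
(\sigma-\eps-\eta_j/2)[u=u_b]-\sigma[u=u^*]-s\ge a-s.
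\]
This proves \eqref{eq:debt}.

A round can increase $D_{>j}(u)$ only if $u=u_b$ and $\sigma>0$. After such a round, $x(u)\le4R+1=H_j+4R_j+1$. By \eqref{eq:debt}, we thus have $D_{>j}(u)\le5R_j+1$ after every round. Step (ii) adds less than $1$, so $D_{j+1}(u)\le5R_j+2\le11R_{j+1}$ at every moment.
\end{proof}

\begin{lemma}\label{lem:borrowers}
For $1\le j\le J$, the numbers of borrowers of all $j$-phases sum to $O(2^{4j/5}n)$.
\end{lemma}
\begin{proof}
Let $i=\lfloor j/5\rfloor$, so that $i+1\le j$. A \emph{descent} of a row $u$ is a run of consecutive rounds such that $x(u)>H_{i+1}$ at the start of the first round, $H_i<x(u)\le H_{i+1}$ at the start of all others, and $x(u)\le H_i$ after the last. Different descents of one row are disjoint.

During a descent, the height falls by more than $2R_i$. Let $s$ be the spill of $z_i(u)$ during the descent. Summing \eqref{eq:height} over its rounds and applying Observation~\ref{obs:counter}(i) to $z_i(u)$ gives
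\[
2R_i\le R_i+s+\sum\big((\eps+\eta_i/2)[u=u_b]+\sigma[u=u^*]\big).
\]
If $u=u^*$ in a round other than the first, then $x(u_b)\le H_{i+1}$ and so $\sigma\le\eta_i$. Therefore
\[
R_i-1\le s+\eta_i\sum\big([u=u_b]+[u=u^*]\big).
\]
We sum this over all descents of all rows and use Lemma~\ref{lem:main}(ii). The total number $T$ of descents satisfies $T(R_i-1)\le30n^{3/2}+2\eta_in^2$, so $T=O(16^in)$.

Every $j$-phase except the last has exactly $Q_j\ge2k_i$ borrowers, and each of them is live and above $H_j\ge H_{i+1}$ when it borrows. By Lemma~\ref{lem:rows}, at most $k_i$ of them are live and above $H_i$ at the end of the phase. Each of the others has died or made a descent within the phase. Only the at most $n$ rows that contain a cell of Maker can be borrowers, and a row dies only once. The sum in question is therefore at most $Q_j+2(n+T)=O(16^in)$.
\end{proof}

\paragraph{The Columns.}
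We can now show that the repayments compensate for almost all loans.

\begin{lemma}\label{lem:budget}
The total spill of all budgets is $O(n^{3/2})$.
\end{lemma}
\begin{proof}
Fix $1\le j\le J$. Apply Observation~\ref{obs:counter}(ii) to the function that equals $y^2/(2R_j)$ on $[0,R_j]$. When $a$ is added to a budget of value $y$, the increase of this function plus the spill is at most $ay/R_j+a^2/(2R_j)$. Hence the total spill of the budgets $y_j(v)$ is at most
\begin{equation}\label{eq:two}
\sum\frac{ay}{R_j}+\sum\frac{a^2}{2R_j},
\end{equation}
where both sums run over all additions to these budgets, including the negative ones.

We begin with the second sum. A cell is the main cell at most $30$ times. So the $j$-loans from one column during one $j$-phase amount to at most
\begin{equation}\label{eq:pending}
30\eta_jQ_j=O(2^{-5j}R).
\end{equation}
A repayment is at most $1\le2^{-5j}R$. Thus every addition has $|a|=O(2^{-5j}R)$. Repayments do not exceed loans in total, so $\sum|a|\le2\eta_jn^2=O(8^jn^{3/2})$. The second sum is therefore $O(2^{-j}n^{3/2})$.

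We split the first sum into the contributions of the individual loans and repayments. Fix a $j$-phase and a row $u$. At each moment of the phase, before the loans are added at its end, let
\[
c=\max\{y_j(v)/R_j:(u,v)\text{ is free}\}\in[0,1],
\]
with $c=0$ if $u$ is dead. During this time no budget $y_j(v)$ grows and no cell becomes free, so $c$ is non-increasing. A repayment of size $\alpha$ by $u$ contributes exactly $-c\alpha$. A loan to $u$ is taken at a free cell $(u,v)$, and $y_j(v)$ does not grow until the loan is added to it. So the loan contributes at most $c\eta_j$, with $c$ evaluated when the loan is taken.

If $u$ is not a borrower, its total contribution is at most $0$. Otherwise, let $a_1,\dots,a_t$ be the successive changes of $D_j(u)$ during the phase, including write-offs. Let $c_1\ge\dots\ge c_t$ be the corresponding values of $c$, and put $c_{t+1}=0$. The contribution of $u$ is at most the amount written off from $D_j(u)$ during the phase plus
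\[
\sum_{i=1}^tc_ia_i=\sum_{i=1}^t(c_i-c_{i+1})(a_1+\dots+a_i)\le11R_j,
\]
where we used Lemma~\ref{lem:debt}.

Let $W_j$ be the total amount ever written off from the debts $D_j$. By Lemma~\ref{lem:borrowers}, the expression \eqref{eq:two} is at most $W_j+O(2^{-j/5}n^{3/2})$. Step (v) and Lemma~\ref{lem:main}(ii) give $\sum_jW_j\le30n^{3/2}$. Summing over $j$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:frac}]
Breaker follows Strategy~\ref{strat:frac}. The rows are handled by Lemma~\ref{lem:rows}. For a column $v$, let $S(v)$ be the sum, over the whole game, of the $0$-loans from $v$ and the spills of $z(v),y_1(v),\dots,y_J(v)$. All $0$-loans together amount to at most $\eta_0n^2$. So Lemmas~\ref{lem:main} and~\ref{lem:budget} give $\sum_vS(v)=O(n^{3/2})$.

After any round, the lead in $v$ is at most
\[
\sum\big([v=v_m]-[v=v_b]\big)+(\text{loans from }v)-(\text{repayments placed in }v),
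\]
where the sum runs over the rounds so far. Maker has at most $n$ cells in $v$. By Observation~\ref{obs:counter}(i), the sum is thus at most $R+\eta_0n/2=O(R)$ plus the spill of $z(v)$. For $j\ge1$, the same observation and \eqref{eq:pending} show that the $j$-loans from $v$ exceed the repayments of debts $D_j$ placed in $v$ by at most $R_j+O(2^{-5j}R)$ plus the spill of $y_j(v)$. Hence the lead in $v$ never exceeds $O(R)+S(v)$. At most $n/4$ columns have $S(v)>\frac4n\sum_{v'}S(v')$, and the right side is $O(R)$.
\end{proof}

\paragraph{Choosing the Main Cell.}
It remains to prove Lemma~\ref{lem:main}. Its first part allows an error of only $P_J=O(R)$, far less than the error in its second part. We achieve this with logarithmic barriers. These do not work against each other, because all of them prefer higher rows.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
A basic counter of capacity $R_j$ and value $z$ has \emph{potential} $z^3/(3R_j^2)$ and \emph{price} $\pi=(1-\eta_j/4)(z/R_j)^2\in[0,1]$.

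\begin{claim}\label{cl:counter}
If $(1-\eta_j/2)p-q$ is added to such a counter, where $p,q\in\{0,1\}$, then the increase of its potential plus its spill is at most $\pi(p-q)+(p+q)(2^{-j}-12\cdot2^j\pi)/R$.
\end{claim}
\begin{proof}
Put $a=(1-\eta_j/2)p-q$ and $\rho=z/R_j$. Then $|a|\le1$ and $a^2\le p+q$. Extend the potential to $\mathbb R$ as in Observation~\ref{obs:counter}(ii). Its derivative at $z$ is $\rho^2$, and on $(-\infty,z+1]$ the derivative is Lipschitz with constant $2(z+1)/R_j^2$. So the quantity in question is at most
\[
\rho^2a+(p+q)\Big(\frac\rho{R_j}+\frac1{R_j^2}\Big)=\pi(p-q)+(p+q)\Big(\frac\rho{R_j}+\frac1{R_j^2}-\frac{\eta_j\rho^2}4\Big).
\]
Since $\rho/R_j\le\eta_j\rho^2/8+2/(\eta_jR_j^2)$ and $\eta_j\le1$, the last bracket is at most $3/(\eta_jR_j^2)-\eta_j\pi/8$. The claim follows from the definition of $\eta_j$.
\end{proof}

At the start of a round, let $\pi(v)$ be the price of $z(v)$. Let $\pi_j(u)$ be the price of $z_j(u)$ if $x(u)>H_j$, and $0$ otherwise. Define
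\[
h(u,v)=\pi(v)-\sum_{j=0}^J\pi_j(u).
\]
Breaker also keeps numbers $L_j\in[0,P_j)$ for $0\le j\le J$, initially $0$. With $\mu_j=L_j/(P_j-L_j)$, he chooses as the main cell a free cell $(u,v)$ that maximises
\[
h(u,v)+\sum_{j=0}^J\mu_jf_j(x(u)+1).
\]
After Maker's move, he replaces $L_j$ by $(L_j+\Delta_j)_+$, where $\Delta_j=f_j(x(u_m)+1)-f_j(x(u_b)+1)$. The cell $m$ was free when $b$ was chosen, so
\begin{equation}\label{eq:greedy}
\sum_j\mu_j\Delta_j\le\gamma,\qquad\text{where }\gamma=h(b)-h(m).
\end{equation}
For $L<P_j$, put $\psi_j(L)=-P_j\log(1-L/P_j)-L$. This function is non-negative, vanishes at $0$ and increases on $[0,P_j)$. In particular, $\psi_j(L_+)\le\psi_j(L')$ whenever $L\le L'<P_j$.

\begin{claim}\label{cl:barrier}
The update keeps every $L_j$ below $P_j$ and increases $\sum_j\psi_j(L_j)$ by at most $\gamma+2(1+|\gamma|)^2/R$.
\end{claim}
\begin{proof}
As every $f_j$ is non-decreasing, the numbers $\Delta_j$ are all non-negative or all non-positive. In the first case, let $\Delta'_j=\Delta_j$. In the second case, let $\Delta'_j=t\Delta_j$, where $t\in[0,1]$ is chosen such that $\sum_j\mu_j\Delta'_j=\min\{\gamma,0\}$. This is possible by \eqref{eq:greedy}. In both cases,
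\[
\Delta_j\le\Delta'_j,\qquad|\Delta'_j|\le1,\qquad|\mu_j\Delta'_j|\le|\gamma|,\qquad\sum_j\mu_j\Delta'_j\le\gamma.
\]
Put $s_j=(1+\mu_j)\Delta'_j$. Then $|s_j|\le1+|\gamma|\le J+3\le P_j/2$, and
\[
1-\frac{L_j+\Delta'_j}{P_j}=\Big(1-\frac{L_j}{P_j}\Big)\Big(1-\frac{s_j}{P_j}\Big)>0.
\]
This proves the first statement. Using $-\log(1-y)\le y+y^2$ for $|y|\le1/2$, we obtain
\[
\psi_j\big((L_j+\Delta_j)_+\big)-\psi_j(L_j)\le-P_j\log\Big(1-\frac{s_j}{P_j}\Big)-\Delta'_j\le\mu_j\Delta'_j+\frac{(1+|\gamma|)^2}{P_j}.
\]
Now sum over $j$ and use \eqref{eq:par}.
\end{proof}

Each round increases $L_j$ by at least $\Delta_j$, and $L_j$ stays in $[0,P_j)$. This proves (i).

For (ii), let $\Psi$ be the sum of all $\psi_j(L_j)$ and of the potentials of all basic counters. In a given round, put $E=\sum_j2^j\big(\pi_j(u_b)+\pi_j(u_m)\big)$. By Claim~\ref{cl:counter}, the increase of the potentials of the basic counters plus their spill is at most $-\gamma+(6-12E)/R$. The Cauchy--Schwarz inequality gives $\big(\sum_j\pi_j(u)\big)^2\le2\sum_j2^j\pi_j(u)$ for every row $u$. Hence
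\[
(1+|\gamma|)^2\le\Big(2+\sum_j\pi_j(u_b)+\sum_j\pi_j(u_m)\Big)^2\le12+6E.
\]
By Claim~\ref{cl:barrier}, the sum $\sum_j\psi_j(L_j)$ increases by at most $\gamma+(24+12E)/R$. So in each round, the increase of $\Psi$ plus the spill is at most $30/R$. Since $\Psi$ starts at $0$ and is never negative, the total spill is at most $30n^2/R$.
\end{proof}

\section{The Matrix Game}\label{sec:matrix}

We now turn the fractional strategy into one that claims whole cells.

\thmmatrix*

Sampling a cell with probability equal to its mass could bring back an error of order $\sqrt{n\log n}$. Breaker avoids this by slightly favouring the cells of small mass, which costs the main cell very little. Put $\eps=n^{-1/2}$ and $\delta=n^{-1/6}$.

\begin{strategy}\label{strat:round}
Breaker simulates the Fractional Matrix Game and follows Proposition~\ref{prop:frac} there. In each round he claims one random cell. A cell other than the main cell is chosen with probability $1+\delta$ times the mass it receives in this round, and the main cell is chosen with the remaining probability. In the simulation, Maker makes her real move and also deletes the chosen cell. If some cell is the main cell $30$ times without being chosen, Breaker abandons the simulation and plays arbitrarily.
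\end{strategy}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
Breaker follows Strategy~\ref{strat:round}. Given the past, he misses the main cell with probability at most $2n^{-1/3}$. There are at most $n^8$ cells, so he abandons the simulation with probability at most $n^8(2n^{-1/3})^{30}=O(n^{-2})$. Until then, both games have the same free cells at the start of every round.

Fix a line $X$ and a round of the simulation. Let $a$ be the mass placed in $X$ in this round, and let $A$ indicate that the chosen cell lies in $X$. Put $\kappa=\delta/2$ and $\kappa'=(1+3\eps)\kappa$. We show that, given the past,
\begin{equation}\label{eq:super}
\mathbb E\,e^{\kappa a-\kappa'A}\le1.
\end{equation}
If the main cell is not in $X$, then $\mathbb P(A=1)=(1+\delta)a$. The expectation is then at most
\[
\exp\big(\kappa a-(1+\delta)a(1-e^{-\kappa})\big)\le1,
\]
because $(1+\delta)(1-\kappa/2)\ge1$. If the main cell is in $X$, put $q=1-a\le n^{-1/3}$, so that $\mathbb P(A=0)=(1+\delta)q$. For large $n$ we have $(1+\delta)(e^{\kappa'}-1)\le(1+3\delta)\kappa$, and the expectation equals
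\[
e^{-\kappa(q+3\eps)}\big(1+(1+\delta)q(e^{\kappa'}-1)\big)\le e^{3\kappa(\delta q-\eps)}\le1.
\]

Let $B$ be the total mass placed in $X$ so far and $B'$ the number of Breaker's cells in $X$. By \eqref{eq:super}, $e^{\kappa B-\kappa'B'}$ is a non-negative supermartingale that starts at $1$. So the probability that $B-(1+3\eps)B'$ ever reaches $\sqrt n$ is at most $e^{-\kappa\sqrt n}=e^{-n^{1/3}/2}$. There are at most $2n^4$ lines. Hence, with probability at least $1-1/n$, this happens for no line and the simulation is never abandoned.

In that event, consider a line whose real lead is positive after some round. It has $B'\le n$, so its real lead exceeds its simulated lead by $B-B'\le3\eps n+\sqrt n=4\sqrt n$. The play is therefore $(C_2+4)$-safe.
\end{proof}

\section{Concluding Remarks}\label{sec:end}

We have determined the surplus of $K_n$ and $K_{n,n}$ up to a constant factor. The constant in our upper bound is very large, mainly because we require the number of high rows to drop by a factor of $2^{40}$ from one level to the next.

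\begin{problem}
Does $\sur(K_{n,n})/\sqrt n$ converge, and if so, to which value?
\end{problem}

Density enters our argument in Lemma~\ref{lem:rows} and in \eqref{eq:pending}, where we count the high rows of the whole board. In a sparse graph, one would have to count them in every neighbourhood separately.

\begin{problem}
Is $\sur(G)=O(\sqrt d)$ for every graph $G$ of maximum degree $d$?
\end{problem}

Finally, our strategy uses freely that additional edges never harm Breaker. This fails in the two-sided discrepancy game of \citet{akss}.

\begin{problem}
Can Breaker keep the absolute value of the lead at every vertex of $K_n$ below $O(\sqrt n)$?
\end{problem}

\appendix
\section{Appendix}\label{sec:app}

\subsection{Minimum Degree and Connectivity}

We use the theorem of \citet{es}: if a family $\mathcal F$ of subsets of the board satisfies $\sum_{A\in\mathcal F}2^{-|A|}<1/2$, then Breaker, moving second, can claim an element of every member of $\mathcal F$.

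\corconn*

\begin{proof}
Connectivity is at most minimum degree, and by the lower bound in \eqref{eq:old} Maker can keep Breaker's minimum degree at most $n/2-c\sqrt n$. It remains to show that Breaker can build an $(n/2-O(\sqrt n))$-connected graph.

Call a pair $(A,B)$ of disjoint vertex sets \emph{large} if $|A|\ge100\sqrt n$ and $|B|\ge n/4$. There are at most $3^n$ large pairs. In the random graph $G(n,n^{-1/2})$, the expected number of edges across a large pair is at least $25n$. By Chernoff's inequality, the number is below $2n$ with probability at most $e^{-3n}$. So for large $n$ there is a spanning subgraph $F$ of $K_n$ with maximum degree at most $2\sqrt n$ and with at least $2n$ edges across every large pair.

Breaker treats $F$ and $K_n-F$ as separate boards and answers on the board where Maker has just played. If that board is full, he claims an arbitrary edge, which cannot harm him. Since $3^n2^{-2n}<1/2$, he can claim an edge of $F$ across every large pair. On $K_n-F$, Theorem~\ref{thm:general} gives him minimum degree at least $d'=n/2-C'\sqrt n$ for some constant $C'>0$.

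Delete at most $d'-100\sqrt n$ vertices from his graph. Every remaining component has at least $100\sqrt n$ vertices, and at least $n/2$ vertices remain. If there were several components, the smallest one and the union of the others would form a large pair with no Breaker edge across it. Hence the remaining graph is connected.
\end{proof}

\end{document}
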